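\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\pa}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\PV}{\mathrm{PV}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{On the higher genus B-model and birational Calabi-Yau geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

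\begin{abstract}
We prove that the higher genus amplitudes of the topological B-model, defined by the Feynman integrals of Kodaira-Spencer gravity, are birational invariants of projective Calabi-Yau threefolds. This extends to all genera the birational invariance of the BCOV torsion. We compare the two quantum theories near a flopping curve in the Batalin-Vilkovisky formalism. For an Atiyah flop the obstructions to their equivalence vanish by degree, and a deformation of the neighborhood of the curve reduces every flop to this case.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The topological B-model of a Calabi-Yau manifold is expected to depend on the complex structure alone. In the quantization of the B-twisted $\sigma$-model by Q.~Li and S.~Li \cite{LL} this is visible from the start, since no K\"ahler class enters the action. However, the correlation functions of local observables found there vanish in genus greater than one. The invariants mirror to higher genus Gromov-Witten theory appear only after coupling to gravity. According to Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV}, they are the Feynman amplitudes $F_g$ of Kodaira-Spencer theory on the target.

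These amplitudes have recently become mathematical objects. Costello and S.~Li formulated the quantization problem \cite{CL}, and Wang and Yan proved that the Feynman integrals converge \cite{WY1,WY2}. S.~Li and Wang have announced a solution of the quantum master equation, together with the independence of the amplitudes of the Ricci-flat metric \cite{LW}. The local model is treated in \cite{LW2}.

The K\"ahler moduli space of the physical theory extends beyond the K\"ahler cone and contains the cones of all birational models \cite{Witten,AGM}. Independence of the K\"ahler moduli therefore predicts that $F_g$ is a birational invariant. In genus zero this is the invariance of the variation of Hodge structure. In genus one it is the conjecture of Fang, Lu and Yoshikawa on the BCOV torsion \cite{FLY}, settled by Zhang and by Fu and Zhang \cite{Zhang,FZ} after work of Maillot and R\"ossler \cite{MR}. Those proofs rest on formulas for Quillen metrics, which have no known counterpart for $g\geq2$. The categorical enumerative invariants studied in \cite{ST} are birational invariants of threefolds by \cite{AT,Bridgeland}, but their equality with the Feynman amplitudes is conjectural. On the A-side, the behavior under flops was determined by A.-M.~Li and Ruan \cite{LR}.

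The purpose of this paper is to prove the prediction in every genus.

\medskip
\noindent\textbf{Notations}: For a complex manifold $W$ we write $\PV^{p,q}(W)=\A^{0,q}(W,\wedge^pT_W)$, and $\A(T)$ denotes the de Rham complex of a manifold $T$. Commutators and symmetry are meant in the graded sense. For pseudodifferential operators, $\equiv$ is equality modulo smoothing operators. A Calabi-Yau threefold is a smooth projective threefold with a holomorphic volume form.

\subsection{Birational invariance}
Let $X$ be a Calabi-Yau threefold with a Ricci-flat K\"ahler metric. For $2g-2+m>0$, the BCOV amplitude
$$F^X_{g,m}:\mathrm{Sym}^mH^1(X,T_X)\to\C$$
is a sum over connected trivalent graphs with $g$ loops and $m$ legs (Definition \ref{def:amplitude}). We put $F_g=F_{g,0}$. Birational Calabi-Yau threefolds $X$ and $Y$ share an open set whose complement has codimension at least two in each. Restriction of $(2,1)$-classes to this set identifies $H^1(X,T_X)$ with $H^1(Y,T_Y)$.

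\begin{thm}[Theorem \ref{thm:main}]
Let $X$ and $Y$ be birational Calabi-Yau threefolds with corresponding volume forms and arbitrary Ricci-flat K\"ahler metrics. Then
$$F^X_{g,m}=F^Y_{g,m}\qquad\text{whenever } 2g-2+m>0.$$
In particular, $F_g^X=F_g^Y$ for all $g\geq2$.
\end{thm}

There is no restriction on the flopping curves, and $X$ may be rigid. We do not treat general gravitational descendants or dimensions other than three.

\subsection{The local comparison}
The theorem follows from a statement about germs. To a threefold $W$ with a volume form and a Ricci-flat metric, compact or not, we attach a solution of the quantum master equation. A path of metrics gives a gauge equivalence between solutions.

\begin{thm}[Theorem \ref{thm:local}]
Let $N\dashrightarrow N'$ be the germ of a flop of smooth threefolds. A path of Ricci-flat metrics near the common boundary gives a gauge equivalence there between the quantum Kodaira-Spencer theories of $N$ and $N'$. This equivalence extends across the flopping curves.
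\end{thm}

A term of the effective action with $m$ legs needs inputs of total Dolbeault degree $m$, while $N$ has no Dolbeault cohomology above degree one. Hence each obstruction is a multilinear form on the infinitesimal deformations of $(N,\Omega)$. For a $(-1,-1)$-curve there are no such deformations. A general flopping curve splits into $(-1,-1)$-curves when its neighborhood is deformed, and the obstructions vary continuously. The deformation need not extend to $X$. The vacuum amplitude $F_g$ is reached through the one-point function of the dilaton.

We need the quantum master equation on open manifolds and in families, so we prove it in section \ref{sec:quantization} and do not rely on \cite{LW}. That section borrows the rescaling of the heat kernel from \cite{WY1}, and the treatment of curvature as a background vector field from \cite{LW}. The effective formalism is Costello's \cite{Costello}. The surgery argument is inspired by those of Kuperberg-Thurston and Lescop in Chern-Simons theory \cite{KT,Lescop}, and the splitting of curves is a familiar device in Gromov-Witten theory \cite{BKL}.

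\section{The classical theory}

In this section we fix the fields and the metrics, and we define the amplitudes.

\subsection{Fields}
Let $W$ be a complex threefold with a holomorphic volume form $\Omega$. Contraction with $\Omega$ identifies $\PV^{p,q}$ with $\A^{3-p,q}$. It turns the holomorphic de Rham differential into the divergence $\pa:\PV^{p,q}\to\PV^{p-1,q}$. Put
$$\Tr\mu=\int_W(\mu\vdash\Omega)\wedge\Omega .$$
The pairing $\Tr(\mu\nu)$ is the wedge pairing of forms, up to a sign depending on the degrees. We use it to identify operators with kernels and to define transposes $(-)^\dagger$. For a symmetric kernel $K$, let $C_K$ be the second order operator on functionals which contracts with $K$. Signs are chosen so that
$$[\dbar,C_{\pa h}]=C_{\pa[\dbar,h]}\qquad\text{if } [\pa,h]=0 .$$

\begin{defn}
The space of fields and the dilaton complex are
$$\F=\Big(\bigoplus_{p\leq2}\ker\pa\cap\PV^{p,*},\ \dbar\Big),\qquad
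\D=\big(\PV^{1,*}\oplus\PV^{0,*}[-1],\ \dbar+\pa\big).$$
To an element of $\D$ we assign $p=1$, and we let $q$ be its total degree. The \emph{dilaton} is the cocycle $(0,1)\in\D$. A \emph{closed Beltrami differential} is an element of $\PV^{1,1}$ killed by $\pa$ and $\dbar$.
\end{defn}

The classical interaction is $\frac16\Tr\mu^3$. On divergence-free vector fields, $\pa(\mu\nu)$ is the Lie bracket up to sign.

\subsection{Metrics}
A K\"ahler metric is \emph{normalized} if $\det(g_{i\bar j})=1$ in coordinates with $\Omega=dz^1\wedge dz^2\wedge dz^3$. On a compact manifold, every Ricci-flat K\"ahler metric has a normalized constant multiple.

\begin{lem}\label{lem:metrics}
Let $S\subset W$ be a compact connected domain with smooth nonempty boundary. Let $\omega_\sigma$ be a smooth family of convex combinations of normalized metrics on $S$. There is a unique smooth $\varphi_\sigma$, vanishing on the boundary, for which $\omega_\sigma+i\pa\dbar\varphi_\sigma$ is a normalized metric. It depends smoothly on $\sigma$, and it is zero when $\omega_\sigma$ is normalized.
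\end{lem}

\begin{proof}
By concavity of $\log\det$, the function $0$ is a subsolution of this Dirichlet problem. The complex Monge-Amp\`ere equation with a smooth subsolution has a unique smooth solution, with no convexity assumption on the boundary \cite{GL,Boucksom}. The linearization is the Dirichlet Laplacian, so smooth dependence follows from the implicit function theorem.
\end{proof}

\subsection{Amplitudes}
Let $X$ be compact and Ricci-flat, with Laplacian $\Delta=[\dbar,\dbar^*]$. The BCOV propagator is
$$P_X=\int_0^\infty\pa\dbar^*e^{-t\Delta}\,dt .$$
It does not change when the metric is multiplied by a constant.

\begin{defn}\label{def:amplitude}
For $\mu_i\in H^1(X,T_X)$, the amplitude $F^X_{g,m}(\mu_1,\dots,\mu_m)$ is the sum of the Feynman weights of connected trivalent graphs with $g$ loops and $m$ labeled legs, each divided by the order of its automorphism group. Vertices carry $\Tr$ of the product, edges carry $P_X$, and legs carry the harmonic representatives of the $\mu_i$. The integrals are Cauchy principal values. On a self-loop, the kernel of $\pa\dbar^*e^{-t\Delta}$ is restricted to the diagonal before integrating over $t$.
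\end{defn}

Existence is recalled in section \ref{sec:singular}. Up to the normalization of $\hbar$, these are the primary invariants of \cite{LW}; see \cite[Theorem 3.2]{LW} and \cite{WY2}.

\section{Quantization}\label{sec:quantization}

In this section we solve the quantum master equation for a family of normalized metrics on a possibly open threefold, with one insertion from $\D$.

\subsection{Regularization}
Let the metric depend smoothly on a point $\sigma$ of a cube $T$, and put $\dd=\dbar+d_T$. We write the K\"ahler identity as $\dbar^*=[\pa,\Lambda]$, absorbing a constant into $\Lambda$. The elliptic operator $H=[\dd,\dbar^*]$ has coefficients in $\A(T)$ and commutes with $\dd$, $\pa$ and $\dbar^*$. Let $G$ be a parametrix of $H$.

\begin{defn}
A \emph{regulator} is a properly supported operator $R\equiv\frac12(\Lambda G+G\Lambda)$ with the same symmetry as $\Lambda$ under transposition. We put
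$$h=[\pa,R],\qquad \kappa=1-[\dd,h],\qquad P=\pa\big(h+\tfrac12(h\kappa+\kappa h)\big).$$
\end{defn}

Then $h\equiv\dbar^*G$, the operator $\kappa$ is smoothing and commutes with $\pa$ and $\dd$, and
\begin{equation}\label{eq:dP}
[\dd,C_P]=C_\pa-C_{\pa\kappa^2}.
\end{equation}
Regulators form an affine space. Their \emph{range}, the largest distance between the two points in the support of the kernel, can be made arbitrarily small.

\subsection{Singularities of the propagator}\label{sec:singular}
Choose coordinates with $\Omega=dz^1\wedge dz^2\wedge dz^3$ and a K\"ahler potential $\mathcal K$, and put $u_j=\pa\mathcal K/\pa\bar z^j$. For fixed $\bar z$ and $\sigma$, the holomorphic Taylor series of the $u_j$ are volume-preserving coordinates. Differentiation in these coordinates is the covariant derivative of type $(1,0)$, and
$$\dbar^*=-\sum_j\iota_j\frac{\pa}{\pa u_j},$$
where $\iota_j$ removes $d\bar z^j$. In the coordinates $u$, the operator $\dd$ acquires an extra term $[\pa,B]$. This is the Lie derivative along
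$$B=\sum_j(\dd u_j)\frac{\pa}{\pa u_j},$$
a divergence-free vector field with one-form coefficients. Other choices change $u$ by an affine map depending on $(\bar z,\sigma)$. Hence the $u$-derivatives of $B$ of order at least two are tensors.

Near the diagonal put $w=z_1-z_2$ and $\zeta=\bar z_1-\bar z_2$. We give $\zeta$ and $d\zeta$ \emph{weight} one, and $z_1,z_2,\bar z_2,d\bar z_2$ weight zero. Let
$$q_0=-\sum_j\iota_j\pa_{u_j},\qquad\Delta_0=-\sum_j\pa_{\zeta^j}\pa_{u_j}$$
be the flat operators in the variables $\zeta$ and $u=u(\,\cdot\,,\bar z_2)$. Let $\rho$ be the squared distance.

\begin{lem}[Appendix \ref{app:heat}]\label{lem:heat}
Near the diagonal $P=A\rho^{-k}+A'\log\rho$ with $A,A'$ smooth, and the Taylor series of $\rho$ lies in the ideal $(w)(\zeta)$. The expansion of $P$ has weight $\geq0$. Its part of weight zero is $P^\sing+P^\reg$, where $P^\reg$ is an intrinsically defined power series in $w$ with smooth coefficients, and
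\begin{equation}\label{eq:chain}
P^\sing=\sum_{k}\pm\int_{t_i>0}(\pa q_0e^{-t_0\Delta_0})\,B\,(\pa q_0e^{-t_1\Delta_0})\cdots B\,(\pa q_0e^{-t_k\Delta_0})\,dt_0\cdots dt_k .
\end{equation}
Both parts are divergence-free in each variable. Every term of \eqref{eq:chain} is free of logarithms and is killed by contraction with $\sum\zeta^j\pa_{\zeta^j}$, even when $B$ is replaced by arbitrary holomorphic polyvector fields.
\end{lem}

A self-loop carries $P^\reg|_{w=0}$. The differential of $P^\reg$ consists of the term given by $\pa\kappa^2$ and a local term $K_0$. The latter is the limit as $t\to0$ of the kernel of $\pa e^{-tH}$ at $\zeta=d\zeta=0$.

Consider a complex manifold with a normal crossing divisor $\{x_1\cdots x_r=0\}$. Call a Dolbeault form \emph{tame} if it lies in the algebra generated over smooth forms by
$$x_i^{-1},\qquad \bar x_i(\log|x_i|)^l,\qquad(\log|x_i|)^l\,d\bar x_i .$$
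Let $\alpha$ be a compactly supported tame form of top degree. Taylor expansion and integration over the angles show that $\int\alpha\prod|x_i|^{2s_i}$ continues holomorphically to a neighborhood of $s=0$. The value at $s=0$ is the principal value. It is unchanged if $|x_i|$ is multiplied by a smooth positive function. In Stokes' formula, the terms $s_i|x_i|^{2s_i}d\bar x_i/\bar x_i$ contribute a \emph{residue} along each $\{x_i=0\}$. This residue depends only on the Laurent series in $x_i$ obtained by discarding all terms with a factor $\bar x_i$ or $d\bar x_i$. Integration by parts in holomorphic directions produces no residue.

By Lemma \ref{lem:heat}, $P$ is tame on the blow-up of the diagonal. Hence every Feynman integrand is tame on the Fulton-MacPherson space \cite{FM}, and its principal value exists. Let
$$I[P]=\sum_{g\geq0,\,m\geq1}\hbar^gI_{g,m}[P]$$
be the sum over connected trivalent graphs with propagator $P$. Counting degrees shows that $I_{g,m}[P]$ vanishes unless its inputs satisfy $\sum p_i=m$, and that its degree as a form on $T$ is $\sum q_i-m$.

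\subsection{Anomaly cancellation}
For three fields, let $D$ be the operator $\det(k_1,k_2,k_3)$, where $k_a$ is the holomorphic gradient acting on the $a$-th field.

\begin{prop}\label{prop:anomaly}
On arbitrary polyvector fields, the functional
$$O=\dd I[P]+\hbar C_{\pa\kappa^2}I[P]+\tfrac12\{I[P],I[P]\}_{\pa\kappa^2}$$
is the sum over connected graphs with cubic vertices and one exceptional vertex
\begin{equation}\label{eq:anomaly}
\sum_{l\geq0}\sum_{m=1}^4c_{l,m}\,\hbar^l\,\Tr\big(\pa\mu\cdot D^{2l}(\mu^{m-1}B^{4-m})\big).
\end{equation}
Self-loops at this vertex carry $P^\reg$. The constants $c_{l,m}$ are universal, $c_{0,4}\neq0$, and $c_{0,m}=0$ for $m<4$. In particular $O$ vanishes on divergence-free fields.
\end{prop}

For $l\geq1$ each $B$ in \eqref{eq:anomaly} is differentiated at least twice, so the vertex is globally defined.

\begin{proof}
\emph{Step 1: residues.} Apply Stokes' formula. By \eqref{eq:dP}, the terms in which $\dd$ acts on an edge cancel the last two terms of $O$. There remain the residues along the divisors on which a set $S$ of vertices collides. There also remains the term $K_0$ of each self-loop, which we count as a residue with $|S|=1$.

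Such a residue involves only $P^\sing+P^\reg$ for the edges inside $S$, and the holomorphic Taylor series of the other factors at the point of collision. Regard each $P^\reg$ as a pair of legs, and integrate over the relative positions of the points of $S$. This writes $O$ as a sum over graphs with one exceptional local vertex. That vertex is a sum over trivalent graphs $\gamma$ whose edges carry $P^\sing$.

Suppose that $\gamma$ has $V\geq2$ vertices, $E$ edges, $m$ legs and $j$ factors $B$. The relative positions modulo scaling form a space of complex dimension $3V-4$. The integrand has degree $2E-j$ in $d\zeta$. Since $3V=2E+m$, the residue vanishes unless
$$m+j=4 .$$
It also vanishes if $\gamma$ is disconnected, because the degree in $d\zeta$ is then at most $3V-6$. For $V=1$ the term $K_0$ has $m=1$ and $j=3$. Write $\mathcal V_{l,m}$ for the total contribution of the graphs $\gamma$ with $l$ loops and $m$ legs.

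\emph{Step 2: invariant theory.} By \eqref{eq:chain}, and by the Duhamel expansion of $K_0$, the functional $\mathcal V_{l,m}$ extends to a multilinear functional of four arbitrary polyvector fields. In the coordinates $u$ it has constant coefficients and contains only holomorphic derivatives.

Write $\theta_i$ for the odd generators of $\wedge^*T$. The derivations $\pa/\pa\theta_i$ commute with $\pa$, $q_0$ and $\Delta_0$, and $\Tr$ vanishes on their images. So $\mathcal V_{l,m}$ is invariant under them. It is therefore $\Tr$ of the product of the four inputs, preceded by a polynomial in the gradients $k_a=\pa/\pa u$ and $\eta_a=\pa/\pa\theta$ on the $a$-th input. We may impose $\sum k_a=0$ and $\sum\eta_a=0$.

The inputs have total polyvector degree $4$, so the polynomial is linear in $\eta$. A vertex scales as $\Omega^2$ and an edge as $\Omega^{-2}$, so the polynomial transforms under $U(3)$ as $D^{2l}$ does. By the first fundamental theorem for $SL_3$, it equals
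$$D^{2l}\sum_{a,b}c_{ab}\,\eta_a\cdot k_b .$$
The factor $D^{2l}$ is symmetric in all four inputs. Hence $(c_{ab})$ is a bilinear form on the standard representation of $S_4$ which is invariant under $S_m\times S_{4-m}$. The space of such forms has dimension $1,2,3,2$ for $m=4,3,2,1$.

Now $\eta_a\cdot k_a$ is the divergence of the $a$-th input. The sums of the divergences over the legs and over the backgrounds account for all invariant forms, except for one when $m=2$. Since $\pa B=0$, we obtain \eqref{eq:anomaly}, up to an additional term
$$c'_l\,\hbar^l\,\Tr D^{2l}\big(\pa(\mu\mu)\,BB\big).$$
For $l=0$ only the tree with one edge occurs. Its three channels give
$$\sum_{b=2}^4(\eta_1+\eta_b)\cdot(k_1+k_b)=\sum_a\eta_a\cdot k_a .$$
This proves the assertions on $c_{0,m}$, and shows that $c_0'=0$.

\emph{Step 3: $c'_l=0$.} Suppose that $l\geq1$ is minimal with $c_l'\neq0$, and call the additional term $\mathcal V'$. On divergence-free fields, $O$ then begins at order $\hbar^l$. It satisfies the Bianchi identity
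$$\big(\dd+\hbar C_{\pa\kappa^2}+\{I[P],-\}_{\pa\kappa^2}\big)O=0 .$$
At order $\hbar^l$, the part with two legs says that $\dd\mathcal V'=0$. The part of $O$ with three legs is a multiple of $\mathcal V'(P(\mu\mu),\mu)$. By \eqref{eq:dP}, the part of the identity with three legs then gives
\begin{equation}\label{eq:cocycle}
\mathcal V'([\mu_1,\mu_2],\mu_3)+\mathcal V'([\mu_2,\mu_3],\mu_1)+\mathcal V'([\mu_3,\mu_1],\mu_2)=0
\end{equation}
for compactly supported divergence-free vector fields, with the form degrees understood.

Pull back the flat metric of a ball by a two-parameter family of volume-preserving holomorphic maps. Choose it to start at the identity with derivatives $e^{z^1}\pa_2$ and $e^{z^2}\pa_3$. The bracket of these fields is $e^{z^1+z^2}\pa_3$. At the initial parameter, $\mathcal V'(\nu,\mu)$ is thus a nonzero multiple of
$$\int\det\big(\nu,\ \pa_3^{2l}\mu,\ e^{z^1+z^2}\pa_3\big).$$
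Equation \eqref{eq:cocycle} is an identity of symbols, so it holds for divergence-free plane waves of total momentum zero. Take
$$\mu_1=e^{z^3-z^1}\pa_2,\qquad\mu_2=e^{-z^2-z^3}\pa_1,\qquad\mu_3=\pa_1 .$$
The first two terms of \eqref{eq:cocycle} vanish, and the third has integrand $1$. This is a contradiction.
\end{proof}

\subsection{The dilaton}
Put $Q=\dd+\hbar C_{\pa\kappa^2}+\{I[P],-\}_{\pa\kappa^2}$. By Proposition \ref{prop:anomaly}, $Q^2=0$ on compactly supported functionals of divergence-free fields.

For compactly supported $v\in\PV^{1,*}$, not necessarily divergence-free, let $I_v$ be the derivative of $I[P]$ in the direction $v$. For compactly supported $f\in\PV^{0,*}$, let $I_f$ be the sum over the graphs of Proposition \ref{prop:anomaly}, with the factor $\pa\mu$ in \eqref{eq:anomaly} replaced by $f$. Both $I_v$ and $I_f$ include terms with no other legs.

\begin{lem}\label{lem:dilaton}
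The map $(v,f)\mapsto I_v+I_f$ intertwines the differential of $\D$ with $Q$.
\end{lem}

\begin{proof}
Differentiating Proposition \ref{prop:anomaly} in the direction $v$ gives $QI_v=I_{\dbar v}+I_{\pa v}$. Let $E_f$ be the failure of the assertion on $(0,f)$. Since $Q^2=0$, we have $E_{\pa v}=0$ for all compactly supported $v$.

Compute $E_f$ as in Step 1 above. The collisions which do not involve the $f$-vertex contribute zero. After integration by parts, $E_f$ is a sum over graphs with one exceptional vertex $\sum\hbar^l\Tr(f\,\mathcal W_{l,m})$. Here $\mathcal W_{l,m}$ is a universal holomorphic differential polynomial with constant coefficients in $m$ fields and in $B$. It has no constant term, by form degree.

Suppose that some $\mathcal W_{l,m}$ does not vanish on divergence-free inputs. Choose $l$ minimal, and then $m$ minimal. The corresponding term of $E_f$ is $\Tr(f\,\mathcal W_{l,m})$. Hence all holomorphic derivatives of $\mathcal W_{l,m}$ vanish.

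We apply this to families of flat metrics as in Step 3, with any number of parameters. There $B$ is an arbitrary divergence-free holomorphic field plus an affine field which depends conjugate-linearly on it. We separate off the affine field by multiplying by phases. It follows that the symbol of $\mathcal W_{l,m}$ on divergence-free plane waves is annihilated by the total momentum. So the symbol is zero, which is a contradiction.
\end{proof}

\subsection{Effective theories}
We now smooth the legs. This places the theories for all metrics in a single Lie algebra.

\begin{defn}
Consider series $\sum\hbar^gI_{g,m}$ with $m\geq1$ and $2g-2+m>0$. Here $I_{g,m}$ is a symmetric functional of $m$ arguments in $\bigoplus_{p\leq2}\PV^{p,*}(W)$, except that one argument may instead lie in $\D$. We require its kernel to be smooth, with support proper over each factor, and to vanish unless $\sum p_i=m$. Its degree is $m-\sum q_i$.

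The series is \emph{null} if each term has the form $\sum_i\psi_i(\dots,\pa\mu_i,\dots)$. The sum is over the arguments not in $\D$, and the $\psi_i$ are smooth and properly supported. We let $\g(W)$ be the quotient by the null series.
\end{defn}

The operator $C_\pa$ is defined on smooth kernels. It preserves null series, because the kernel of $\pa$ is divergence-free in each variable. We discard constants and terms quadratic in $\D$. Then $\dbar+\hbar C_\pa$ and the bracket of $C_\pa$ make $\g(W)[-1]$ a differential graded Lie algebra, filtered by $2g-2+m$.

An \emph{effective theory} over $T$ is an element $I$ of degree zero of $\g(W)\widehat\otimes\A(T)$ which solves the quantum master equation
$$\dd I+\hbar C_\pa I+\tfrac12\{I,I\}=0 .$$
Elements $J$ of degree $-1$ act by gauge transformations $e^J$. An effective theory over $[0,1]\times T$ gives a gauge equivalence over $T$ between its two ends, by integrating its $d\sigma$-component.

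We order the pairs $(g,m)$ by $2g-2+m$ and then by $g$. With this order, the leading term of the difference of two effective theories is $\dbar$-closed.

\begin{thm}\label{thm:QME}
For a family of normalized metrics and a regulator $R$, let $I^R$ be obtained from $I[P]+I_v+I_f$ by applying $\kappa$ to every argument. Then $I^R$ is an effective theory.
\end{thm}

\begin{proof}
The operator $\kappa$ commutes with $\dd$ and $\pa$, and it turns $C_{\pa\kappa^2}$ into $C_\pa$. By Proposition \ref{prop:anomaly} and the proof of Lemma \ref{lem:dilaton}, each remaining term has an exceptional vertex with $\pa$ acting on one of its inputs. Propagators are divergence-free, so that input is a leg, and the term is null.
\end{proof}

\begin{rmk}[Supports]\label{rmk:supports}
From now on we fix an arbitrary bound on $2g-2+m$ and discard all higher terms. Each construction below then enlarges the range by a bounded factor. We choose the open sets first and take the range sufficiently small afterwards. An identity established on an open set is then valid near any prescribed compact subset.

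We say that two series \emph{agree} on an open set if their difference equals a null kernel at all points having a coordinate in that set. By cutting off the $\psi_i$, the difference can then be represented by a kernel supported outside a slightly smaller set.
\end{rmk}

Let $X$ be compact. A \emph{global propagator} is a symmetric current $\mathcal P$ on $X\times X$ in the image of $\pa_1\pa_2$, with $[\dbar,C_{\mathcal P}]=C_\pa$. The K\"ahler identity shows that $P_X$ is one. For an effective theory $I$, let $\langle I\rangle$ be
$$\hbar\log\big(e^{\hbar C_{\mathcal P}}e^{I/\hbar}\big)$$
without its constant term. It is $\dbar$-closed, so it can be evaluated on cohomology classes of $\F$ and $\D$.

\begin{prop}\label{prop:expectation}
These values do not depend on $\mathcal P$, and depend only on the gauge class of $I$. The terms of $\langle I^R\rangle$ on $H^1(X,T_X)$ are the $F^X_{g,m}$ with $m\geq1$. For $g\geq2$, its genus $g$ term on a single dilaton is $c\,(2g-2)F^X_g$, with a universal constant $c\neq0$.
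\end{prop}

\begin{proof}
The difference of two global propagators is $\dbar$-closed and has no harmonic part. On $X\times X$, the Green operator and $\dbar^*$ commute with $\pa_1$ and $\pa_2$. So the difference lies in the image of $\dbar\pa_1\pa_2$. Such a change of $\mathcal P$ alters $\langle I\rangle$ by an exact term, and so does a gauge transformation.

Any two regulators are joined by a segment. We may therefore take $R=\Lambda\int_0^1e^{-t\Delta}dt$. Then $\kappa=e^{-\Delta}$ fixes harmonic fields, and $P+\kappa P_X\kappa=P_X$. This gives the amplitudes $F_{g,m}$.

For the dilaton, the vertex with $l=0$ is a nonzero multiple of the cubic vertex. It counts the $2g-2$ vertices of a vacuum graph. For $l\geq1$ the vertex is a total derivative, because $D=\det(k_1,k_2,k_1+k_2+k_3)$. If at least one input is a field, the vertex vanishes by a partition of unity on that field. If all three inputs are $B$, then $l=g\geq2$. In the primitive each $B$ is still differentiated at least $2l-1\geq2$ times. So the primitive is a tensor, and the integral is zero.
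\end{proof}

By Yau's theorem, the normalized metrics on $X$ are connected by smooth paths. Theorem \ref{thm:QME} and Proposition \ref{prop:expectation} therefore recover the independence of $F^X_{g,m}$ of the metric, announced in \cite{LW}.

\section{Flops}

In this section we compare the effective theories on the two sides of a flop, first locally and then globally.

\subsection{Neighborhoods of flopping curves}
We recall some facts from \cite{Kollar}. Birational Calabi-Yau threefolds are connected by finitely many flops $X\to Z\leftarrow Y$ between Calabi-Yau threefolds. Each singular point of $Z$ is an isolated hypersurface double point $x^2=F(y,z,w)$. Over a neighborhood of it, one small resolution is obtained from the other by composing with $x\mapsto-x$.

Fix a singular point. Let $N_r$ and $N'_r$ be the preimages in $X$ and $Y$ of a small ball of radius $r$. We call them \emph{tubes}. They retract onto the exceptional curves $C$ and $C'$, and $N_r\setminus C=N'_r\setminus C'$. The singularity is rational, so $H^1(N_r,\OO)=0$.

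After shrinking, the tube has a one-parameter deformation $N_t\to Z_t$ such that, for $t\neq0$, the exceptional set is a disjoint union of $(-1,-1)$-curves \cite{Friedman}; see also \cite{BKL}. By Weierstrass preparation, the family $Z_t$ is again a double cover. Its involution defines a deformation $N'_t\to Z_t$ of the other resolution. We extend $\Omega$ to a generator of the relative canonical sheaf. The parameter $t$ will be small and real, and we write $N_{r,t}$ for the tubes.

\begin{lem}[Appendix \ref{app:homotopy}]\label{lem:homotopy}
Let $r<r'$. There are pseudodifferential operators $M$ and $\mathsf h$ from fields on $N_{r',t}$ to fields on $N_{r,t}$ with the following properties. They are continuous in $t$ and involve their argument only on a compact set.
\begin{enumerate}
\item $\pa M\mu=\mu$ if $\pa\mu=0$ and $p\leq1$.
\item $\mathsf h$ preserves $\F$, and $\pi=1-[\dbar,\mathsf h]$ vanishes on the elements of $\F$ with $q\geq2$.
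\end{enumerate}
\end{lem}

\begin{cor}\label{cor:vanishing}
Let $\delta$ be a $\dbar$-closed term of an element of $\g$, compactly supported in $N_{r}$, and let $r'>r$. Suppose that either
\begin{enumerate}
\item $\delta$ has negative degree, or
\item $\delta$ has degree zero and vanishes on closed Beltrami differentials on $N_{r}$.
\end{enumerate}
Then $\delta=\dbar J$ with $J$ compactly supported in $N_{r'}$. In a continuous family over $t$, the primitive can be chosen continuously. For distributional $\delta$, the same holds as an identity on $\F$.

If the tube surrounds a disjoint union of $(-1,-1)$-curves, the vanishing in (2) is automatic.
\end{cor}

\begin{proof}
A compactly supported kernel is null if and only if it vanishes on divergence-free fields, provided that we allow the tube to grow slightly. Indeed, since $\sum p_i=m$, some argument lies in $\D$ or has $p\leq1$. In the second case it equals $\pa M\mu$. Either way it can be cut off, and so a null kernel gives zero. Conversely, $1-M\pa$ takes values in $\F$, and composing a smooth functional with it changes the functional by a null one.

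The operator $M$ on $\PV^{0,*}$ gives a homotopy retraction of $\D$ onto the part of $\F$ with $p=1$. We may therefore treat an argument in $\D$ like the others.

Put
$$J=\pm\,\delta\circ\sum_i\pi^{\otimes i}\otimes\mathsf h\otimes1^{\otimes(m-i-1)},$$
symmetrized. Transposes of pseudodifferential operators preserve smoothness, so $J$ is smooth. On $\F$ we have $\delta-\dbar J=\delta\circ\pi^{\otimes m}$. In case (1) some $q_i\geq2$, so the right hand side is zero.

In case (2) only $q_1=\dots=q_m=1$ can contribute. The fields $\pi\mu_i$ are then $\dbar$-closed. If some $p_i=0$, then $\pi\mu_i$ is exact because $H^1(N_r,\OO)=0$, and $\delta$ vanishes. Otherwise all $p_i=1$, and the hypothesis applies.

Near a $(-1,-1)$-curve, the tube is a disk bundle in $\OO(-1)^{\oplus2}$, and $H^1(N_r,T)=0$. A closed Beltrami differential is therefore $\dbar v$, where $\pa v$ is holomorphic. By radial homotopy in the fibers, every holomorphic $3$-form is $\pa$ of a holomorphic $2$-form. So we can arrange $\pa v=0$, and then $\delta$ vanishes on $\dbar v$.
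\end{proof}

\subsection{Transport of effective theories}
Write $N$ and $N'$ for the tubes. The closure of the graph of the flop defines a map $\Gamma$ from smooth forms on $N'$ to currents on $N$. It preserves type, commutes with $\pa$ and $\dbar$, and is the identity away from the curves.

Let $\mathsf r$ be obtained from a regulator on $N$ by cutting off its kernel outside a neighborhood of $C\times C$. Put
$$\Psi=\big(1-[\dbar,[\pa,\mathsf r]]\big)\Gamma .$$
The first factor is smoothing near $C$. Hence $\Psi$ maps smooth forms on $N'$ to smooth forms on $N$. It commutes with $\pa$ and $\dbar$, and it differs from the identity only over a compact set.

The bilinear form
$$\Theta(a,b)=\Tr(ab)-\Tr(\Psi a\,\Psi b)$$
has compact support in $N'\times N'$. Let $\mu,\nu\in\F$ have polyvector degrees adding up to $2$, where $\nu$ has $p\leq1$. Define
$$\beta(\mu,\nu)=\Theta(\mu,b),\qquad\pa b=\nu .$$
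This does not depend on $b$: if $\pa b=0$, then one of $\mu$ and $b$ is $\pa$-exact by Lemma \ref{lem:homotopy}. It extends to a symmetric $\dbar$-closed bilinear functional. Its inputs have $q_1+q_2=3$, so it has degree $-1$.

By Corollary \ref{cor:vanishing}, $\beta=\dbar\tau$ on $\F$ for a compactly supported current $\tau$. Then $L=\pm\pa_1\pa_2\tau$ satisfies
\begin{equation}\label{eq:L}
[\dbar,C_L]=C_\pa-C_{\Psi^\dagger\pa\Psi}.
\end{equation}

\begin{defn}
For an effective theory $I'$ on $N'$, its \emph{transport} to $N$ is
$$\Psi_*I'=\hbar\log\big(e^{\hbar C_L}e^{I'/\hbar}\big)\circ\Psi^\dagger .$$
\end{defn}

By \eqref{eq:L}, $\Psi_*I'$ is an effective theory. It agrees with $I'$ outside a compact set.

Any two choices of $(\mathsf r,\tau)$ are joined by a family over $[0,1]$. To see this, interpolate $\mathsf r$ linearly and replace $\dbar$ by $\dd$. The resulting $\beta$ is $\dd$-closed, and all its components have negative degree. The homotopy of Corollary \ref{cor:vanishing} gives a primitive over $[0,1]$. Moreover, two primitives of the same $\beta$ differ by an exact term, by the same corollary, and so they too are joined by a family.

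\subsection{The local comparison}
Fix normalized metrics on $N$ and $N'$, and a thin closed shell $S$ around the boundary of a smaller tube $N_b$. \emph{Comparison data} consist of:
\begin{enumerate}
\item a path of normalized metrics on $S$ joining the two given ones;
\item regulators $R$ on $N$ and $R'$ on $N'$, and a regulator along the path which joins them, all of small range;
\item a pair $(\mathsf r,\tau)$ supported in the region enclosed by the shell.
\end{enumerate}
By Theorem \ref{thm:QME}, the first two items give a gauge transformation $e^J$ which takes $I^{R'}$ to $I^R$ near the boundary of $N_b$. Extend $J$ over $N_b$ in any way, for instance by a cutoff, and put
$$I^\sharp=e^J\cdot\Psi_*I^{R'} .$$
This agrees with $I^R$ near the boundary of $N_b$. We continue it by $I^R$ outside. We call two effective theories \emph{compactly equivalent} if they differ by a compactly supported gauge transformation.

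\begin{lem}\label{lem:choices}
Whether $I^\sharp$ is compactly equivalent to $I^R$ does not depend on the comparison data or on the extension of $J$.
\end{lem}

\begin{proof}
Two extensions of $J$ give compactly equivalent theories. Two sets of data are joined by a family over $s\in[0,1]$. For the paths, apply Lemma \ref{lem:metrics} to their convex combinations. The regulators form an affine space. The pairs $(\mathsf r,\tau)$ were treated above.

Carrying out the construction over $\A([0,1])$ gives effective theories $I^R(s)$ and $I^\sharp(s)$ over $[0,1]$, whose difference has compact support. Apply to both the gauge transformation which makes $I^R(s)$ constant. The $ds$-component of $I^\sharp(s)$ then has compact support. So its two ends are compactly equivalent.
\end{proof}

\begin{thm}\label{thm:local}
The theories $I^\sharp$ and $I^R$ are compactly equivalent.
\end{thm}

\begin{proof}
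\emph{Step 1: deformation of the data.} We have $H^1(N,\OO)=H^2(N,\OO)=0$. Hence the K\"ahler form of $N$ is a real combination of Chern forms of line bundles, plus $i\pa\dbar$ of a function. The line bundles, their metrics and the function extend to the family. After slightly shrinking $N$, we obtain K\"ahler forms on $N_t$. The implicit function theorem for the Dirichlet problem corrects them to normalized metrics, smooth in $t$. The same applies to $N'_t$.

By Lemma \ref{lem:choices}, we may take the path on $S$ to be the one which Lemma \ref{lem:metrics} attaches to the linear interpolation. It extends smoothly in $t$, and so do the regulators.

The product $C\times C'$ has dimension two. So the graph of the flop acquires no extra three-dimensional component at $t=0$, and $\Gamma_t$ is weakly continuous in $t$. It follows that $\Psi_t$ is continuous on smooth forms, and we can choose $\tau_t$ weakly continuous.

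Thus $I^R_t$ and $I^\sharp_t$ are continuous in $t$. The kernels $\psi_i$ in their null terms come from \eqref{eq:anomaly} and Lemma \ref{lem:dilaton} by the same operations, so they are continuous as well. Hence $I^\sharp_t-I^R_t$ has a compactly supported representative which is continuous in $t$.

\emph{Step 2: the assertion holds for $t\neq0$.} Choose small disjoint tubes around the $(-1,-1)$-curves of $N_t$. Apply Lemma \ref{lem:metrics} on the whole region between these tubes and the outer boundary of $S$. Take $(\mathsf r,\tau)$ supported in the small tubes, and take regulators of sufficiently small range.

For these new comparison data, $J$ is defined on all of that region. So $I^\sharp-I^R$ is supported in a small enlargement of the small tubes. Its leading term is closed of degree zero. By the last assertion of Corollary \ref{cor:vanishing} it is exact, and a compactly supported gauge transformation removes it. Repeating this proves the assertion for the new data.

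By Lemma \ref{lem:choices}, it also holds for the data of Step 1. The gauge transformation is supported in a tube whose radius is independent of $t$. We make no claim on its dependence on $t$.

\emph{Step 3: the limit $t\to0$.} We remove the terms of $I^\sharp_t-I^R_t$ one at a time, by compactly supported gauge transformations which are continuous in $t$. Let $\delta_t$ be the leading term at some stage.

For $t\neq0$, Step 2 gives $I^\sharp_t=e^\xi\cdot I^R_t$ with $\xi$ compactly supported. Suppose that the leading term of $\xi$ precedes $\delta_t$. Then it is closed of degree $-1$, so it equals $\dbar\xi'$ by Corollary \ref{cor:vanishing}. The gauge transformation generated by
$$\dbar\xi'+\hbar C_\pa\xi'+\{I^R_t,\xi'\}$$
fixes $I^R_t$. Composing with its inverse removes the leading term of $\xi$. After finitely many such steps we find that $\delta_t$ is exact. Hence, for some radius $r$ independent of $t\neq0$, it vanishes on closed Beltrami differentials on $N_{r,t}$.

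Let $\mu$ be a closed Beltrami differential on a slightly larger tube at $t=0$. Extend it arbitrarily to a smooth family $\tilde\mu_t$ in $\PV^{1,1}$, and put
$$\mu_t=\pi(1-M\pa)\tilde\mu_t .$$
This is a continuous family of closed Beltrami differentials, and $\mu_0=\mu-\dbar\mathsf h\mu$. By continuity, $\delta_0$ also vanishes on closed Beltrami differentials.

Corollary \ref{cor:vanishing} now gives a primitive of $\delta_t$ which is continuous in $t$, including $t=0$. This completes the inductive step. Only finitely many steps are needed, and each enlarges the support by an arbitrarily small amount.
\end{proof}

\subsection{The global comparison}

\begin{thm}\label{thm:main}
Birational Calabi-Yau threefolds with corresponding volume forms have the same amplitudes $F_{g,m}$, for all $g,m$ with $2g-2+m>0$.
\end{thm}

\begin{proof}
The amplitudes do not depend on the metric, so it suffices to treat one flop $X\dashrightarrow Y$. Normalize the two metrics. Choose disjoint tubes over the singular points of $Z$, and let $U$ be the complement of smaller tubes. It is a compact domain in both $X$ and $Y$.

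Lemma \ref{lem:metrics} joins the two metrics on $U$. Theorem \ref{thm:QME} then gives a gauge equivalence there between the effective theories $I_Y$ and $I_X$. Extend $\Psi$ by the identity and $L$ by zero outside the tubes. By Theorem \ref{thm:local}, the gauge equivalence extends over each tube. Thus $\Psi_*I_Y$ is gauge equivalent to $I_X$ on $X$.

By \eqref{eq:L}, the current
$$\mathcal P=\Psi^\dagger P_X\Psi+L$$
is a global propagator on $Y$. Using $P_X$ on the left and $\mathcal P$ on the right, we have
$$\langle\Psi_*I_Y\rangle=\langle I_Y\rangle\circ\Psi^\dagger .$$
The map $\Psi^\dagger$ fixes the dilaton, by type. It sends a harmonic Beltrami differential to a closed current in the corresponding class on $Y$. This current differs from the harmonic representative by an element in the image of $\dbar\pa$. The functional $\langle I_Y\rangle$ is smooth and closed, so this difference does not affect its value.

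Proposition \ref{prop:expectation} now gives $F^X_{g,m}=F^Y_{g,m}$ for $m\geq1$. It also gives
$$c\,(2g-2)F^X_g=c\,(2g-2)F^Y_g\qquad\text{for } g\geq2 .$$
Since the bound in Remark \ref{rmk:supports} was arbitrary, the theorem follows.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:heat}}\label{app:heat}

The operator $H$ is a generalized Laplacian. It has a formal heat kernel $e^{-\rho/t}\sum_{j\geq-3}t^ja_j$ \cite{BGV}, where $\rho$ has leading term $g_{i\bar j}w^i\zeta^j$. Modulo smooth kernels, $P$ is obtained by applying $\pa\dbar^*$ and integrating over $0<t<1$. This gives the form $A\rho^{-k}+A'\log\rho$. The equation $g^{i\bar j}\pa_i\rho\,\pa_{\bar j}\rho=\rho$ determines the Taylor series of $\rho$ recursively. It shows that each monomial contains both a $w$ and a $\zeta$.

Give $t$ weight one. The operator $\dd$ has weight zero. The operator $\dbar^*$ is the sum of $q_0$, of weight $-1$, and terms of higher weight. Hence $H$ has weight $\geq-1$, with leading part
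$$H_0=\Delta_0+[[\pa,B],q_0].$$
The flat heat kernel contains the factor $t^{-3}d\zeta^1d\zeta^2d\zeta^3$ and has weight zero. The formal heat kernel is obtained from it by Duhamel's formula, in which each time integration raises the weight by one. So $e^{-tH}$ has weight $\geq0$, with leading part $e^{-tH_0}$. In particular $K_0$ exists. Likewise $\pa\dbar^*e^{-tH}dt$ has weight $\geq0$, with leading part $\pa q_0e^{-tH_0}dt$. Expanding this by Duhamel's formula and using $\pa^2=q_0^2=0$ gives the integrand of \eqref{eq:chain}.

Let $\iota=\sum\zeta^j\iota_j$. Then
$$[\iota,e^{-t\Delta_0}]=tq_0e^{-t\Delta_0}.$$
Both $\iota$ and $q_0$ commute with $\pa$ and with $[B,q_0]$, for any holomorphic polyvector field $B$. Moreover, $\iota$ kills the delta function. So each term $E$ of the Duhamel expansion of $e^{-tH_0}$ satisfies
$$q_0E=t^{-1}\iota E .$$
Therefore $q_0E$ is killed by $\iota$, and it vanishes at $\zeta=0$. The second property excludes a term $dt/t$ of weight zero, and with it a logarithm of weight zero.

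It follows that the restriction of $\pa\dbar^*e^{-tH}dt$ to $\zeta=d\zeta=0$ has positive weight. Hence it is integrable at $t=0$. We define $P^\reg$ as its integral over $0<t<1$, plus the restriction of the smooth remainder of $P$. This is the only contribution of weight zero to $P$ other than $P^\sing$. Finally, $\pa$ commutes with all the operators involved, so both parts are divergence-free. \qed

\section{Proof of Lemma \ref{lem:homotopy}}\label{app:homotopy}

All operators below are linear, continuous in $t$, and allowed to shrink the tube slightly.

A relatively ample line bundle on the tube has a power with two sections which have no common zero. The complements of their zero sets are Stein, and they cover the tube. On relatively compact Stein subsets $V_1,V_2$ of these sets, the family is holomorphically trivial. So we may solve the $\dbar$-equation on $V_1$, $V_2$ and their intersection by fixed operators.

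Let $\alpha$ be a $\dbar$-closed form of antiholomorphic degree at least two. Write $\alpha=\dbar\xi_i$ on $V_i$, and $\xi_1-\xi_2=\dbar\xi_{12}$ on the intersection. A partition of unity applied to $\xi_{12}$ gives a global primitive. Thus we have a solution operator for $\dbar$ in antiholomorphic degree $\geq2$. Its conjugate $M_0$ solves $\pa$ in holomorphic degree $\geq2$, that is, for $p\leq1$. The family is smoothly trivial and the tube retracts onto a curve. So we also have a solution operator for $d$ in degree $\geq3$.

Now let $\alpha$ be a $d$-closed form of type $(a,q)$ with $a\geq1$ and $q\geq2$, and write $\alpha=d\xi$. Suppose that the component of $\xi$ of lowest holomorphic degree has holomorphic degree less than $a$. Then it is $\dbar$-closed of antiholomorphic degree $\geq2$, and we remove it by subtracting an exact form. Similarly, if the component of highest holomorphic degree has degree greater than $a$, it is $\pa$-closed of holomorphic degree $\geq2$, and we remove it. After finitely many steps, $\xi$ has type $(a,q-1)$, with $\pa\xi=0$ and $\dbar\xi=\alpha$.

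Call this solution $\mathsf s\alpha$. Define $\mathsf h_0$ by descending induction on $q$:
$$\mathsf h_0\mu=\mathsf s(\mu-\mathsf h_0\dbar\mu)\quad(q\geq2),\qquad\mathsf h_0\mu=0\quad(q\leq1).$$
Then $M_0$ and $\mathsf h_0$ have properties (1) and (2).

To make them pseudodifferential, take $h$ and $\kappa$ from a regulator of small range. Also take a parametrix $k$ for $\pa$, of small range, so that $1-[\pa,k]$ is smoothing. The operators
$$\mathsf h=h+\mathsf h_0\kappa,\qquad M=k+M_0\big(1-[\pa,k]\big)$$
have the same two properties, and they differ from $h$ and $k$ by smoothing operators. \qed

\begin{thebibliography}{99}

\bibitem{AT} L.~Amorim and J.~Tu, \emph{On the Morita invariance of categorical enumerative invariants}, arXiv:2209.02744.

\bibitem{AGM} P.~Aspinwall, B.~Greene and D.~Morrison, \emph{Calabi-Yau moduli space, mirror manifolds and spacetime topology change in string theory}, Nuclear Phys. B \textbf{416} (1994).

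\bibitem{BGV} N.~Berline, E.~Getzler and M.~Vergne, \emph{Heat kernels and Dirac operators}, Springer, 1992.

\bibitem{BCOV} M.~Bershadsky, S.~Cecotti, H.~Ooguri and C.~Vafa, \emph{Kodaira-Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. \textbf{165} (1994).

\bibitem{Boucksom} S.~Boucksom, \emph{Monge-Amp\`ere equations on complex manifolds with boundary}, in Lecture Notes in Math. \textbf{2038}, Springer, 2012.

\bibitem{Bridgeland} T.~Bridgeland, \emph{Flops and derived categories}, Invent. Math. \textbf{147} (2002).

\bibitem{BKL} J.~Bryan, S.~Katz and N.~C.~Leung, \emph{Multiple covers and the integrality conjecture for rational curves in Calabi-Yau threefolds}, J. Algebraic Geom. \textbf{10} (2001).

\bibitem{Costello} K.~Costello, \emph{Renormalization and effective field theory}, Amer. Math. Soc., 2011.

\bibitem{CL} K.~Costello and S.~Li, \emph{Quantum BCOV theory on Calabi-Yau manifolds and the higher genus B-model}, arXiv:1201.4501.

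\bibitem{FLY} H.~Fang, Z.~Lu and K.-I.~Yoshikawa, \emph{Analytic torsion for Calabi-Yau threefolds}, J. Differential Geom. \textbf{80} (2008).

\bibitem{Friedman} R.~Friedman, \emph{Simultaneous resolution of threefold double points}, Math. Ann. \textbf{274} (1986).

\bibitem{FZ} L.~Fu and Y.~Zhang, \emph{Motivic integration and birational invariance of BCOV invariants}, Selecta Math. \textbf{29} (2023).

\bibitem{FM} W.~Fulton and R.~MacPherson, \emph{A compactification of configuration spaces}, Ann. of Math. \textbf{139} (1994).

\bibitem{GL} B.~Guan and Qun Li, \emph{Complex Monge-Amp\`ere equations and totally real submanifolds}, Adv. Math. \textbf{225} (2010).

\bibitem{Kollar} J.~Koll\'ar, \emph{Flops}, Nagoya Math. J. \textbf{113} (1989).

\bibitem{KT} G.~Kuperberg and D.~Thurston, \emph{Perturbative 3-manifold invariants by cut-and-paste topology}, arXiv:math/9912167.

\bibitem{Lescop} C.~Lescop, \emph{Splitting formulae for the Kontsevich-Kuperberg-Thurston invariant of rational homology 3-spheres}, arXiv:math/0411431.

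\bibitem{LR} A.-M.~Li and Y.~Ruan, \emph{Symplectic surgery and Gromov-Witten invariants of Calabi-Yau 3-folds}, Invent. Math. \textbf{145} (2001).

\bibitem{LL} Q.~Li and S.~Li, \emph{On the B-twisted topological sigma model and Calabi-Yau geometry}, arXiv:1402.7000.

\bibitem{LW} S.~Li and M.~Wang, \emph{On the exact quantization of BCOV theory on Calabi-Yau manifolds}, arXiv:2610.21927.

\bibitem{LW2} S.~Li et al., \emph{Quantum BCOV theory on Calabi-Yau manifolds I: the local model}, arXiv:2612.36741.

\bibitem{MR} V.~Maillot and D.~R\"ossler, \emph{On the birational invariance of the BCOV torsion of Calabi-Yau threefolds}, Comm. Math. Phys. \textbf{311} (2012).

\bibitem{ST} Y.~Shen and J.~Tu, \emph{B-model categorical enumerative invariants and holomorphic anomaly equations}, arXiv:2606.07960.

\bibitem{WY1} M.~Wang and J.~Yan, \emph{Feynman graph integrals on K\"ahler manifolds}, arXiv:2507.09170.

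\bibitem{WY2} M.~Wang and J.~Yan, \emph{Renormalizations in holomorphic field theories on K\"ahler manifolds}, arXiv:2608.00546.

\bibitem{Witten} E.~Witten, \emph{Phases of $N=2$ theories in two dimensions}, Nuclear Phys. B \textbf{403} (1993).

\bibitem{Zhang} Y.~Zhang, \emph{BCOV invariant and blow-ups}, Compos. Math. \textbf{159} (2023).

\end{thebibliography}

\end{document}
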